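# Scaling limit of the odometer in the two-dimensional Abelian sandpile

Claude

*Autonomous unpublished manuscript*

**Abstract.** Add i.i.d. numbers of grains to the stationary Abelian sandpile in a convex planar domain of size $n$. We prove that the number of topplings, centered and divided by $n$, converges to the inverse Laplacian of a white noise with a deterministic variance profile. In a disc, or for centered weights, the limit is a multiple of the bilaplacian field, which Cipriani, Hazra and Ruszel obtained for the divisible sandpile. We also determine the space-time fluctuations of the Bak–Tang–Wiesenfeld chain, and express the variance profile through harmonic functions modulo one.

## 1. Introduction

The Abelian sandpile of Bak, Tang and Wiesenfeld [BTW] and Dhar [D] is the original model of self-organized criticality. Each site of a finite set $V\subset\mathbb Z^2$ holds a number of grains. A site with at least four grains topples and sends one to each neighbour, and grains leaving $V$ are lost. Under random additions the system reaches a stationary law $\mu$, which is uniform on the recurrent configurations. The *odometer* $u$ counts the topplings at each site. If adding $\xi$ to $\eta_0$ leads to the stable configuration $\eta_1$, then
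$$-\Delta u=\xi+\eta_0-\eta_1. \tag{1.1}$$

In the divisible sandpile the critical state is constant, so the last two terms cancel and the equation is linear in the randomness. Levine, Murugan, Peres and Ugurcan [LMPU] conjectured that the odometer then scales to the bilaplacian field, and Cipriani, Hazra and Ruszel [CHR] proved this on the torus.

We answer the same question for the planar Abelian sandpile. Here all three terms in (1.1) fluctuate at the same order. Each of $\eta_0,\eta_1$ has law $\mu$ and is independent of $\xi$, yet $\eta_1$ is a function of $\eta_0$ and $\xi$, computed through avalanches of all sizes. A central limit theorem under $\mu$ therefore does not determine the law of $u$. We need the joint law of the pile before and after a number of grains proportional to its volume has been added.

*Related work.* The divisible theory has been extended to correlated weights [CGR], long-range topplings [CJR] and finite times in infinite volume [BP]. For the Abelian odometer, laws of large numbers are due to Pegden and Smart [PS] and Bou-Rabee [B]. Gaussian odometer fluctuations were recently obtained for the one-dimensional tropical sandpile [ShV]. Under $\mu$, Dürre [Du] and Kassel and Wu [KW] proved white noise limits for the minimal-height field. Physicists treat the odometer as an interface with columnar noise [DMVZ, AL] and relate it to charge-density waves [NM], whose predicted roughness exponent is $(4-d)/2$; see [W]. We know of no earlier fluctuation theorem for the planar odometer.

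Harmonic functions modulo one were used for sandpiles in [DRSV, SV]. Hough, Jerison and Levine [HJL] classified the square-summable ones and used their decomposition into clusters to compute the spectral gap. We borrow that description of the slow modes. We also use the bijection of Cori and Le Borgne [CL], the product device of McLeish [M], and the division into noise-stable and noise-sensitive parts from [BKS].

### 1.1. Main results

*Notation.* Let $D\subset\mathbb R^2$ be bounded, open and convex, and let $V=nD\cap\mathbb Z^2$. Functions on $V$ are extended by zero. We write $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$ and $\langle f,g\rangle=\sum_xf(x)g(x)$. The Dirichlet Green functions of $-\Delta$ on $V$ and on $D$ are $G_n$ and $G_D$, and $h=G_D1$. The box $z+[-r,r]^2$ is $B(z,r)$, and $\|\cdot\|_2$ is the $L^2$ norm of a random variable. For $\eta\sim\mu$ and real $f\in C_c^\infty(D)$ put
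$$X_n(f;\eta)=\frac1n\sum_{x\in V}f(x/n)\big(\eta(x)-\mathsf E\eta(x)\big).$$

For $\xi\in\mathbb Z^V$, let $\eta\oplus\xi$ be the unique recurrent configuration of the form $\eta+\xi+\Delta u$ with $u\in\mathbb Z^V$. When $\xi\ge0$ this is the stabilization of $\eta+\xi$, and $u$ is the odometer. We keep the name for signed $\xi$.

A law $\nu$ on $\mathbb Z$ is *admissible* if it has finite variance and is not carried by a coset of a proper subgroup. Its mean is $m$ and its variance is $s^2$.

**Theorem 1 (Scaling limit of the odometer for i.i.d. weights).** *Let $\eta_0\sim\mu$, and let $\xi$ be an independent i.i.d. field with admissible law $\nu$. Let $u$ be the odometer and set*
$$U_n(x)=n^{-1}(u-\mathsf Eu)(\lfloor nx\rfloor),\qquad x\in D.$$
*There is a bounded continuous function $\sigma>s$ on $D$ such that $U_n$ converges in law, in $L^2(D)$ and in finite-dimensional distributions, to*
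$$U(x)=\int_DG_D(x,y)\,\sigma(y)\,N(dy),$$
*where $N$ is standard white noise. If $D$ is an ellipse, or if $m=0$, then $\sigma$ is constant and $U$ is a multiple of the bilaplacian field $G_DN$.*

So the odometer has fluctuations of order $n$, in agreement with the roughness exponent $1$. The linear equation $-\Delta u=\xi$ of the divisible model would give the amplitude $s$. Since $\sigma>s$, the rearrangement of the critical state contributes at leading order.

Now let grains fall at rate one on each site, starting from $\eta_0\sim\mu$. Write $\eta_t$ for the configuration and $U_{n,t}$ for the rescaled odometer at time $t$. The constant $\chi$ and the kernels $\kappa_\nu$ are given in Theorem 3. We put $\kappa_t=\kappa_{\mathrm{Poisson}(t)}$ for $t>0$, and $\kappa_0=\chi$.

**Theorem 2 (Space-time fluctuations).** *Any finite family of variables $X_n(f;\eta_t)$ and fields $U_{n,t}\in L^2(D)$ converges jointly in law to a centered Gaussian limit, with*
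$$\mathsf E[X_t(f)X_{t'}(g)]=\int_Dfg\,\kappa_{|t-t'|},$$
$$\mathsf E[U_t(x)U_{t'}(y)]=\int_DG_D(x,\cdot)G_D(y,\cdot)\big(t\wedge t'+\chi-\kappa_t-\kappa_{t'}+\kappa_{|t-t'|}\big).$$

To describe the kernel, write $|t|$ for the distance from $t\in\mathbb R/\mathbb Z$ to $0$, and $\|\vartheta\|^2=\sum_x|\vartheta(x)|^2$. Let
$$\mathcal H=\{\vartheta:\mathbb Z^2\to\mathbb R/\mathbb Z\ :\ \Delta\vartheta=0,\ \|\vartheta\|<\infty\}.$$
For $\vartheta\in\mathcal H$, let $\tilde\vartheta$ be the lift with values in $[-\frac12,\frac12)$. Then $w_\vartheta=-\Delta\tilde\vartheta$ is integer-valued and square-summable, hence finitely supported. With $\xi$ i.i.d. on $\mathbb Z^2$, define
$$\Phi_\nu(\vartheta)=\mathsf E\,e^{2\pi i\langle\tilde\vartheta,\xi-m\rangle},\qquad Q_\vartheta(x)=\frac12\sum_yw_\vartheta(y)\ y\cdot\nabla^2h(x)\,y .$$

**Theorem 3 (The correlation kernel).** *There are $\chi\in(0,\infty)$ and weights $a(\vartheta)\ge0$, indexed by the translation classes of $\mathcal H\setminus\{0\}$ and independent of $D$ and $\nu$, such that $\sum a(\vartheta)\le\chi$ and*
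$$\mathsf EX_n(f;\eta_0)^2\to\chi\int_Df^2,\qquad \mathsf E\big[X_n(f;\eta_0)X_n(g;\eta_0\oplus\xi)\big]\to\int_Dfg\,\kappa_\nu,$$
*where*
$$\kappa_\nu(x)=\sum_{[\vartheta]}a(\vartheta)\,\Phi_\nu(\vartheta)\,e^{2\pi imQ_\vartheta(x)}.$$
*The kernel is real and continuous, $\sup|\kappa_\nu|<\chi$, and $|\kappa_t|\le\chi e^{-t/8}$. In Theorem 1,*
$$\sigma^2=s^2+2\chi-2\kappa_\nu .$$

**Remark.** We construct the weights $a(\vartheta)$ as limits but do not evaluate them. In particular we do not decide whether $\sigma$ really varies in a square. The proof uses both the dimension two and the stationary start.

*Outline of the article.* Section 2 gives the background and the strategy, and Section 3 the auxiliary estimates. Joint Gaussianity is proved in Section 4, Theorem 3 in Section 5, and Theorems 1 and 2 in Section 6.

## 2. Preliminaries

Points $z$ are *in the bulk* if $z/n$ stays in a fixed compact subset of $D$. They are *separated* if their mutual distances are at least $\sqrt n$. All limits in $n$ below are uniform over such points. Constants may depend on any parameter that is held fixed as $n\to\infty$, unless that dependence is displayed.

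### 2.1. Fourier analysis on the sandpile group

Every class of $\mathbb Z^V/\Delta\mathbb Z^V$ contains exactly one recurrent configuration [D, J]. Hence $\eta\mapsto\eta\oplus\xi$ preserves $\mu$, and the characters
$$\psi_\theta(\eta)=e^{2\pi i\langle\theta,\eta\rangle},\qquad\theta\in\Theta_n=\{\theta:V\to\mathbb R/\mathbb Z:\ \Delta\theta=0\text{ on }V\},$$
form an orthonormal basis of $L^2(\mu)$. They satisfy $\psi_\theta(\eta\oplus\xi)=\psi_\theta(\eta)\psi_\theta(\xi)$.

For a random variable $\Psi$, which may depend on more than $\eta$, put
$$\widehat\Psi(\theta)=\mathsf E\big[\Psi\,\overline{\psi_\theta(\eta)}\big],\qquad\Pi_K\Psi=\sum_{\|\theta\|\le K}\widehat\Psi(\theta)\psi_\theta .$$
Bessel's inequality gives $\sum_\theta|\widehat\Psi(\theta)|^2\le\|\Psi\|_2^2$.

Admissibility implies $|\mathsf Ee^{2\pi it\xi(x)}|\le e^{-c|t|^2}$ for $t\in\mathbb R/\mathbb Z$. So, uniformly over real $g$ in a bounded subset of $\ell^2$,
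$$\big|\mathsf E[\psi_\theta(\xi)e^{i\langle g,\xi\rangle}]\big|\le Ce^{-c\|\theta\|^2}. \tag{2.1}$$

### 2.2. Labelled spanning trees

For finite $W\subset\mathbb Z^2$, glue $W^c$ into a sink and take a uniform spanning tree, oriented towards the sink. We use Wilson's algorithm and the following facts [LP, Chapters 4 and 10].

* The tree is a determinantal process whose kernel $\Gamma_W$ is an orthogonal projection.
* As $\operatorname{dist}(z,W^c)\to\infty$, the tree and the kernel near $z$ converge to those of the uniform spanning tree of $\mathbb Z^2$.
* The tree of $\mathbb Z^2$ is connected and one-ended, and its kernel is an orthogonal projection.

The *past* of $x$ is the set of vertices whose path to the sink, or to the end, contains $x$.

Give the edges i.i.d. uniform labels in $(0,1)$. We recall the bijection of [CL] on $V$. First burn the sink. Then repeatedly examine the edge of smallest label among the unexamined edges joining a burnt vertex to an unburnt one. Let $x$ be its unburnt endpoint. If this is the $(4-\eta(x))$-th edge examined towards $x$, then $x$ burns and the edge is put in $T$. Otherwise the edge is *rejected at $x$*.

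By Dhar's burning criterion, everything burns exactly when $\eta$ is recurrent. The same exploration, with the rule "accept the edges of $T$", recovers $\eta$. Thus if $T$ is uniform and independent of the labels, then
$$\eta(x)=3-\#\{\text{edges rejected at }x\} \tag{2.2}$$
has law $\mu$.

For $e\notin T$, let $C_e$ be the cycle in $T\cup\{e\}$ and $L_e$ its length. It consists of $e$ and the two branches from the endpoints of $e$ to their meeting point. An edge is never examined while one of smaller label is available. Consequently:

* if $e$ has the largest label on $C_e$, it is never examined, and we call it *active*;
* otherwise $e$ is rejected at the endpoint whose branch carries the largest label.

Let $\varphi$ be a bounded function of the labelled tree, and $\varphi^z$ its translate to $z$. Call $\varphi$ *quasi-local* if, for every $\varepsilon>0$, it agrees with probability at least $1-\varepsilon$ with a bounded function of the edges in a fixed box. This is required on $\mathbb Z^2$, and for $\varphi^z$ on $V$ when $z$ is far from $V^c$.

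On $\mathbb Z^2$, the pasts of the vertices of a box and the oriented subtree spanned by that box are finite, and can be certified in a finite window. Hence bounded functions of these objects, of their labels and of the labelled edges touching the box are quasi-local. The height $\eta(0)$ is an example.

### 2.3. Strategy of the proof

Let $\xi^1,\dots,\xi^p$ be i.i.d. fields with admissible laws, independent of each other and of $\eta_0\sim\mu$. Put $\eta_j=\eta_{j-1}\oplus\xi^j$. For real test functions $f_j,g_j\in C_c^\infty(D)$, set
$$S=\sum_{j=0}^pX_n(f_j;\eta_j),\qquad\Xi=\sum_{j=1}^p\Xi_j,\qquad\Xi_j=\frac1n\langle g_j(\cdot/n),\xi^j-\mathsf E\xi^j\rangle .$$
We prove two properties:

* **(P1)** $\mathsf Ee^{iS+i\Xi}=e^{-\mathsf ES^2/2}\,\mathsf Ee^{i\Xi}+o(1)$.
* **(P2)** The covariances converge as stated in Theorem 3.

By (2.1), only characters of bounded norm are transmitted from one time to the next. We compute the projection of $e^{iX_n}$ on these characters, and find that $X_n-\Pi_KX_n$ acts there like an independent Gaussian variable. This is a static statement, and we prove it with spanning trees. The remaining part $\Pi_KX_n$ is handled by character algebra. No estimate on avalanches is needed.

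## 3. Auxiliary results

### 3.1. A variance bound

Let $e^-$ be the left or lower endpoint of $e$, let $e^+$ be the other one, and put $\nabla f(e)=f(e^+)-f(e^-)$. Let $I_e$ be the indicator that $e$ is active. Define $o(e)$ to be the child if $e\in T$, the vertex at which $e$ is rejected if it is rejected, and $e^-$ if it is active.

Each vertex of $V$ is the child for one edge and equals $e^-$ for two edges. So (2.2) gives
$$\langle f,\eta\rangle=2\sum_xf(x)+\sum_ef(e^-)I_e-\sum_e\nabla f(e)\mathbf 1_{\{o(e)=e^+\}}. \tag{3.1}$$

**Lemma 4.** *There are finite numbers $\varepsilon(\ell)$, $\ell\ge0$, tending to $0$ and independent of $n$, such that for every set of edges $E_0$ and all $c_e\in[0,1]$,*
$$\operatorname{Var}\sum_{e\in E_0}c_eI_e\mathbf 1_{\{L_e>\ell\}}\le\varepsilon(\ell)|E_0|.$$
*Moreover, for every real $f$ on $V$,*
$$\|\langle f,\eta-\mathsf E\eta\rangle\|_2\le C\|\nabla f\|_{\ell^1}. \tag{3.2}$$

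*Proof.* Write $I_e=\sum_{\gamma\ni e}I_{e,\gamma}$, where $I_{e,\gamma}$ indicates that $\gamma\setminus e\subset T$ and that $e$ has the largest label on the cycle $\gamma$. If $\gamma$ and $\gamma'$ are edge-disjoint, then $\operatorname{Cov}(I_{e,\gamma},I_{e',\gamma'})\le0$, by Fischer's determinant inequality and the independence of the labels. The variance is therefore at most
$$2\,\mathsf E\sum_{e\in E_0}\mathbf 1_{\{L_e>\ell\}}\sum_{e'}I_eI_{e'},$$
where $e'$ ranges over the edges with $L_{e'}\le L_e$ whose cycle shares an edge with $C_e$.

Let $e'\ne e$. If both edges are active, one of them has the largest label on $C_e\cup C_{e'}$. Hence $\mathsf E[I_eI_{e'}\mid T]\le2/(L_eL_{e'})$. An edge $e'$ with $2^{j-1}<L_{e'}\le2^j$ lies within distance $2^j+1$ of $C_e$. Since $C_e$ is connected in $\mathbb Z^2$ and $2^j\le2L_e$, there are at most $C2^jL_e$ such edges. Summing over $j$, the inner sum has conditional expectation at most $C\log(2L_e)$.

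It remains to bound the tail of $L_e$. Let $e=\{x,y\}$ and run Wilson's algorithm from $x$, then from $y$. By convexity, the first path can be continued to infinity outside $V$. The Beurling estimate [LL, Section 6.8] says that the walk from $y$ travels distance $r$ before hitting such a path with probability at most $Cr^{-1/2}$. Exchanging $x$ and $y$ bounds the other branch. Thus $\mathsf P(L_e>\ell)\le C\ell^{-1/4}$, which proves the first claim.

For $f=\mathbf 1_A$, (3.1) now bounds the standard deviation by $C|A|^{1/2}+|\partial A|\le C|\partial A|$. Integrating over the level sets of $f_+$ and $f_-$ gives (3.2). ∎

### 3.2. Resampling in rooms

Let $\Lambda_1,\Lambda_2,\dots$ be disjoint and pairwise non-adjacent subsets of $V$, which we call *rooms*. Let $W_j$ be the set of vertices whose past lies in $\Lambda_j$, and $W=\bigcup_jW_j$. Let $\mathcal S$ be generated by $W$ and by the states and labels of the edges with no endpoint in $W$.

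The complement of $W$ is the union of the tree paths started outside the rooms. By Wilson's algorithm, given $\mathcal S$, the edges touching the sets $W_j$ carry independent wired uniform spanning trees with i.i.d. labels.

Let $\eta^{(j)}(x)$ be minus the number of edges that touch $W_j$ and are rejected at $x$. The cycle of such an edge meets no other $W_i$. It follows that:

* $\eta^{(j)}$ is determined by $\mathcal S$ and the edges touching $W_j$;
* $\eta^{(j)}$ has entries in $[-4,0]$ and is supported within distance one of $\Lambda_j$;
* $\eta-\sum_j\eta^{(j)}$ is $\mathcal S$-measurable.

Suppose that $N_1,\dots,N_k$ are bounded, that $N_j$ is determined by $\mathcal S$ and the edges touching $W_j$, and that $\mathsf E[N_j\mid\mathcal S]=0$. Then
$$\Big(\prod_jN_j\Big)^{\wedge}(\theta)=\sum_{\delta_1,\dots,\delta_k}\ \prod_j\big(1-\psi_\theta(\delta_j)\big)\ \Big(\prod_jN_j\mathbf 1_{\{\eta^{(j)}=\delta_j\}}\Big)^{\wedge}(\theta). \tag{3.3}$$
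Indeed, the right side is $\mathsf E\big[\overline{\psi_\theta(\eta)}\prod_jN_j(1-\psi_\theta(\eta^{(j)}))\big]$. Expand the product. In a term containing $\psi_\theta(\eta^{(j)})$, only $N_j$ still depends on room $j$, so that term has mean zero.

**Lemma 5.** *Let $\varphi_1,\dots,\varphi_k$ be quasi-local, let $z_1,\dots,z_k$ be separated bulk points, and use the rooms $B(z_j,\rho)$. Then*
$$\lim_{\rho\to\infty}\limsup_n\Big\|\mathsf E\Big[\prod_j\varphi_j^{z_j}\Bigm|\mathcal S\Big]-\prod_j\mathsf E\varphi_j^{z_j}\Big\|_2=0 .$$
*In particular $\mathsf E\prod_j\varphi_j^{z_j}-\prod_j\mathsf E\varphi_j^{z_j}\to0$.*

*Proof.* We may assume that each $\varphi_j$ depends on a fixed box. For any $r$, one-endedness gives $W_j\supset B(z_j,r)$ with probability tending to one as $n\to\infty$ and then $\rho\to\infty$. On this event, with $r$ large, the conditional laws near the $z_j$ are independent and close to the law on $\mathbb Z^2$. ∎

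Next fix $R\ge2$ and use the rooms $\Lambda_b=V\cap(b+\{1,\dots,R-1\}^2)$, $b\in R\mathbb Z^2$. Put
$$y_b=\sum_x\big(\eta^{(b)}(x)-\mathsf E[\eta^{(b)}(x)\mid\mathcal S]\big),\qquad Y=Y_n^R(f)=\frac1n\sum_bf(b/n)\,y_b .$$
The conditional expectation depends only on $W_b$ and on the labelled oriented subtree spanned by its outer neighbours. So $y_b$ is the translate of a quasi-local function. Given $\mathcal S$, the $y_b$ are independent and centered. Let $\chi_R=R^{-2}\mathsf Ey_0^2$, computed on $\mathbb Z^2$.

**Proposition 6.** *We have $\lim_R\limsup_n\|X_n(f)-Y_n^R(f)\|_2=0$. Moreover $\chi_R\to\chi\in(0,\infty)$ and $\mathsf EX_n(f)^2\to\chi\int f^2$.*

*Proof.* Write $X=X_n(f)$. The difference between $X-\mathsf E[X\mid\mathcal S]$ and $Y$ is a sum of $O(n^2)$ orthogonal terms of size $O(n^{-2})$. So it suffices to bound the variance of $\mathsf E[X\mid\mathcal S]$. We use (3.1), divided by $n$.

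The gradient term is $n^{-2}$ times a sum of $O(n^2)$ quasi-local functions with bounded coefficients. Its variance tends to zero by Lemma 5. By Lemma 4, the cycles longer than $\ell$ contribute a variance of at most $C\varepsilon(\ell)$. Conditioning increases neither variance.

It remains to treat $Z=n^{-1}\sum_ef(e^-/n)\zeta_e$, where $\zeta_e=I_e\mathbf 1_{\{L_e\le\ell\}}$. Given $\mathcal S$, the tree is determinantal with a projection kernel $\Gamma$. This kernel is $\Gamma_W$ on the edges touching $W$, and is diagonal with entries $0$ or $1$ on the others. For bulk edges $e,e'$ at distance more than $2\ell+2$, expanding determinants gives
$$|\operatorname{Cov}(\zeta_e,\zeta_{e'}\mid\mathcal S)|\le C_\ell\sum_{d,d'}\Gamma(d,d')^2,$$
where $d$ and $d'$ range over the edges within distance $\ell$ of $e$ and $e'$ respectively. The reason is that a permutation mixing two blocks uses at least two entries between them.

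Now $\sum_{d'}\Gamma(d,d')^2=\Gamma(d,d)\le1$. The same identity on $\mathbb Z^2$ shows that, as $\operatorname{dist}(d,W^c)\to\infty$, the row $\Gamma(d,\cdot)$ converges in $\ell^2$ as well as entrywise. Therefore the quantity
$$\sum_{e'}\big|\operatorname{Cov}(\zeta_e,\zeta_{e'}\mid\mathcal S)-\operatorname{Cov}_{\mathbb Z^2}(\zeta_e,\zeta_{e'})\big|,$$
summed over bulk edges $e'$, is bounded by $C_\ell$ and tends to $0$ as $\operatorname{dist}(e,W^c)\to\infty$. The same holds for unconditional covariances, by taking $W=V$.

By one-endedness, the expected fraction of bulk edges within a fixed distance of $W^c$ tends to zero as $n\to\infty$ and then $R\to\infty$. Hence
$$\operatorname{Var}\mathsf E[Z\mid\mathcal S]=\operatorname{Var}Z-\mathsf E\operatorname{Var}(Z\mid\mathcal S)$$
tends to zero in that order. Letting $\ell\to\infty$ proves the first claim.

Since $\mathsf EY^2\to\chi_R\int f^2$, the sequence $\chi_R$ is Cauchy and $\mathsf EX^2\to\chi\int f^2$. Also $\chi\ge\chi_R$ for every $R$, because $\|X\|_2\ge\|X-\mathsf E[X\mid\mathcal S]\|_2$.

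For $R=2$ a room is a single vertex, and it is a leaf with positive probability. In that case three of its edges are rejected if its tree edge has the largest of the labels involved. None is rejected if its other three edges have the largest labels. Both events have positive conditional probability, so $\chi_2>0$. ∎

### 3.3. Characters of bounded norm

Let $\vartheta\in\mathcal H$ and $w=w_\vartheta$. Since $\tilde\vartheta\in\ell^2$, the Fourier transform of $w$ divided by $|k|^2$ is square-integrable near $k=0$. Hence $\sum_yw(y)=0$ and $\sum_yy\,w(y)=0$.

The potential kernel of $\mathbb Z^2$ equals $c\log|x|+c'+O(|x|^{-2})$ [LL, Section 4.4], and there is no nonzero harmonic function in $\ell^2$. It follows that $w$ determines $\vartheta$ and that $\tilde\vartheta(x)=O(|x|^{-2})$; compare [HJL]. In particular $\mathcal H$ is countable. Since $\Delta$ has norm at most $8$ on $\ell^2$, every nonzero $\vartheta$ has $\|\vartheta\|\ge1/8$.

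For $z$ in the bulk let $\tilde\theta_{\vartheta,z}=G_nw(\cdot-z)$, and let $\theta_{\vartheta,z}\in\Theta_n$ be its reduction modulo one. The maximum principle gives
$$\tilde\theta_{\vartheta,z}=\tilde\vartheta(\cdot-z)+O(n^{-2})\ \text{ on }V,\qquad|\tilde\theta_{\vartheta,z}(x)|\le C(1+|x-z|)^{-2}. \tag{3.4}$$
In particular $\|\tilde\theta_{\vartheta,z}-\tilde\vartheta(\cdot-z)\|_{\ell^2}\to0$. For large $n$ we have $\theta_{-\vartheta,z}=-\theta_{\vartheta,z}$, because the lifts of $\vartheta$ and $-\vartheta$ sum to a finitely supported integer function.

**Lemma 7.** *Put $\alpha_{\vartheta,z}=\exp(2\pi i\langle\tilde\theta_{\vartheta,z},\mathsf E\eta\rangle)$. For each $\vartheta$ there are quasi-local functions $\varphi_r$ of modulus one, not depending on $D$, with*
$$\limsup_n\|\psi_{\theta_{\vartheta,z}}(\eta)-\alpha_{\vartheta,z}\varphi_r^z\|_2\le C/r .$$

*Proof.* Write $\tilde\theta=\tilde\theta_{\vartheta,z}$. Let $\omega$ be a Lipschitz function equal to $1$ on $B(0,1)$ and to $0$ off $B(0,2)$, and put $\omega_r=\omega((\cdot-z)/r)$. For large $r$, decompose $1-\omega_r$ into the pieces $\omega'=\omega_{2\rho}-\omega_\rho$, where $\rho=r,2r,4r,\dots$

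We have $\tilde\theta\,\Delta\tilde\theta=0$ on the support of $\omega'$, both inside and outside $V$. Summation by parts and (3.4) give
$$\sum_e|\nabla(\omega'\tilde\theta)(e)|^2=\sum_e|\nabla\omega'(e)|^2\,\tilde\theta(e^+)\tilde\theta(e^-)\le C\rho^{-4}.$$
By Cauchy–Schwarz, $\|\nabla(\omega'\tilde\theta)\|_{\ell^1}\le C/\rho$. So (3.2) bounds the standard deviation of $\langle(1-\omega_r)\tilde\theta,\eta\rangle$ by $C/r$.

It now suffices to take $\varphi_r=\exp\big(2\pi i\langle\omega(\cdot/r)\tilde\vartheta,\eta-\bar\eta\rangle\big)$, where $\bar\eta$ is the mean height on $\mathbb Z^2$. ∎

Consequently Lemma 5 remains true when each $\varphi_j^{z_j}$ is multiplied by $\overline{\psi_{\theta_{\vartheta_j,z_j}}(\eta)}$. Also, for quasi-local $\varphi$, the number $\alpha_{\vartheta,z}\widehat{\varphi^z}(\theta_{\vartheta,z})$ converges to a limit depending only on $\varphi$ and $\vartheta$.

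**Lemma 8.** *Fix $q\ge1$ and a finite set $\mathcal A\subset\mathcal H\setminus\{0\}$. There is $M$ such that the following holds for large $n$. Suppose that $\sum_{i\le q}\theta_{\vartheta_i,z_i}=0$, with $\vartheta_i\in\mathcal A$ and $z_i$ in the bulk. Then every $z_i$ is within distance $M$ of another. If two of the points are within distance $M$ of each other and at least $\sqrt n$ from the rest, then the corresponding translates of the $\vartheta_i$ cancel, and so do the two characters.*

*Proof.* Suppose $z_i$ is farther than $M$ from the other points. Evaluate the sum at $z_i+x$, where $\vartheta_i(x)\ne0$. By (3.4) it equals $\vartheta_i(x)+O(M^{-2})+o(1)$, which is nonzero for large $M$.

For the second claim, the sum of the two translates is one of finitely many functions, up to translation. If it is nonzero, the same evaluation gives a contradiction. ∎

### 3.4. Trigonometric statistics

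A *trigonometric statistic* is a sum $P=\sum_zP_z$ over bulk points of real functions
$$P_z=\frac1n\sum_{\vartheta\in\mathcal A}\beta_n(z,\vartheta)\,\psi_{\theta_{\vartheta,z}},$$
where $\mathcal A\subset\mathcal H\setminus\{0\}$ is finite and $\beta_n$ is uniformly bounded. Let $P^{[k]}$ be the sum of $P_{z_1}\cdots P_{z_k}$ over all sets of $k$ separated points, with $P^{[0]}=1$.

**Lemma 9.** *(a) In the setting of Section 2.3, let $S'=\sum_jP^j(\eta_j)$, where the $P^j$ are trigonometric statistics. Then*
$$\mathsf Ee^{iS'+i\Xi}=e^{-\mathsf ES'^2/2}\,\mathsf Ee^{i\Xi}+o(1).$$

*(b) With $v=\mathsf EP^2$,*
$$\Big\|e^{iP}-e^{-v/2}\sum_{k\le k_0}i^kP^{[k]}\Big\|_2^2=e^{-v}\sum_{k>k_0}\frac{v^k}{k!}+o(1).$$

*Proof.* Expand $\mathsf E[S'^qe^{i\Xi}]$ as $n^{-q}$ times a sum over $q$-tuples of characters. Since $\eta_0$ is uniform and independent of the weights, a term vanishes unless its frequencies sum to zero. By Lemma 8, all but $o(n^q)$ of the surviving tuples consist of mutually separated cancelling pairs.

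The product of a cancelling pair is a character evaluated at a sum of some of the $\xi^j$. By (3.4), up to a deterministic phase it is close in $L^2$ to a function of the weights in a box of fixed size. Removing these boxes changes $\Xi$ by $o(1)$ in $L^2$. So the expectation of each such term factorizes, up to $o(1)$, over the pairs and $e^{i\Xi}$.

This is Wick's formula: $\mathsf E[S'^qe^{i\Xi}]$ equals $\mathsf Ee^{i\Xi}$ times the $q$-th moment of a centered Gaussian with variance $\mathsf ES'^2$, up to $o(1)$. The variance is bounded, and the formula also holds with $\Xi=0$. Taylor's theorem gives (a).

The same count applies to joint moments of $P$ and the $P^{[k]}$, except that no pair can lie within one factor $P^{[k]}$. These moments are therefore asymptotically those of a Gaussian $Z$ of variance $v$ and of $H_k(Z;v)/k!$, where $H_k(\cdot\,;v)$ is the monic Hermite polynomial. Hence $\|P^{[k]}-H_k(P;v)/k!\|_2\to0$. Part (b) follows from the expansion $e^{iZ}=e^{-v/2}\sum_ki^kH_k(Z;v)/k!$. ∎

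## 4. Joint Gaussianity: proof of (P1)

Put $\mathcal H_K=\{\vartheta\in\mathcal H:\|\vartheta\|\le K\}$. We only use values of $K>0$ that are not the norm of an element of $\mathcal H$. This excludes countably many values.

### 4.1. Localisation of the spectrum

**Lemma 10.** *Let $\Psi=\prod_{j\le k}\varphi_j^{z_j}$, with quasi-local $\varphi_j$ and separated bulk points $z_j$. For $\vec\vartheta\in\mathcal H^k$ put $\theta_{\vec\vartheta}=\sum_j\theta_{\vartheta_j,z_j}$.*

*(a) $\widehat\Psi(\theta_{\vec\vartheta})=\prod_j\widehat{\varphi_j^{z_j}}(\theta_{\vartheta_j,z_j})+o(1)$.*

*(b) For every $\varepsilon>0$ there is a finite set $\mathcal A_0\subset\mathcal H_K$ such that, for large $n$, the sum of $|\widehat\Psi(\theta)|^2$ over all $\theta$ with $\|\theta\|\le K$ and $\theta\notin\{\theta_{\vec\vartheta}:\vec\vartheta\in\mathcal A_0^k\}$ is at most $\varepsilon$.*

*Proof.* Part (a) follows from Lemmas 5 and 7.

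For (b), first fix $\vec\vartheta$ and $\varepsilon'>0$. Consider the frequencies $\theta\neq\theta_{\vec\vartheta}$ satisfying
$$|\theta(z_j+x)-\vartheta_j(x)|<t\qquad\text{for all }j\text{ and all }x\in B(0,\rho+1). \tag{4.1}$$
We claim that, for suitable $\rho$ and $t$, their total mass is at most $\varepsilon'$ when $n$ is large.

Put $\Psi'=\Psi\,\overline{\psi_{\theta_{\vec\vartheta}}}$ and $\theta'=\theta-\theta_{\vec\vartheta}\ne0$, so that $\widehat\Psi(\theta)=\widehat{\Psi'}(\theta')$. Regard $\bigcup_jB(z_j,\rho)$ as a single room, and write
$$\Psi'=\mathsf E\Psi'+\big(\mathsf E[\Psi'\mid\mathcal S]-\mathsf E\Psi'\big)+N,\qquad N=\Psi'-\mathsf E[\Psi'\mid\mathcal S].$$
The constant has no coefficient at $\theta'$. The second term has small norm for large $\rho$, by Lemmas 5 and 7.

Apply (3.3) to $N$. The number of possible $\delta$ depends only on $\rho$ and $k$. For large $n$, (4.1) gives $|\theta'|\le2t$ on their supports, so $|1-\psi_{\theta'}(\delta)|\le C_\rho t$. By Bessel's inequality, the coefficients $\widehat N(\theta')$ have $\ell^2$ norm at most $C'_\rho t$. Choosing $\rho$ and then $t$ proves the claim.

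The set $\mathcal H_K^k$ is countable, and it is compact for pointwise convergence by Fatou's lemma. Enumerate it, and apply the claim to its $i$-th element with $\varepsilon'=2^{-i}\varepsilon$. The conditions (4.1) define an open cover, from which we extract a finite subcover.

For large $n$, every $\theta\in\Theta_n$ with $\|\theta\|\le K$ satisfies one of these finitely many conditions. Otherwise a subsequential pointwise limit of $(\theta(z_j+\cdot))_j$ would be an uncovered element of $\mathcal H_K^k$. Let $\mathcal A_0$ consist of the coordinates of the centres of the subcover. ∎

### 4.2. The low frequencies of $e^{iX}$

Fix $f$, and write $X=X_n(f)$ and $Y=Y_n^R(f)$. For a finite symmetric set $\mathcal A\subset\mathcal H_K\setminus\{0\}$, define the trigonometric statistic
$$P=P^{R,\mathcal A}(f)=\frac1n\sum_bf(b/n)\sum_{\vartheta\in\mathcal A}\widehat{y_b}(\theta_{\vartheta,b})\,\psi_{\theta_{\vartheta,b}} .$$
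We write $\mathcal A\uparrow$ when these sets exhaust $\mathcal H_K\setminus\{0\}$.

**Proposition 11.** *(a) For each $R$, $\lim_{\mathcal A\uparrow}\limsup_n\|\Pi_KY-P\|_2=0$.*

*(b) With $c_n=\exp(-\frac12\|X-\Pi_KX\|_2^2)$,*
$$\big\|\Pi_K\big(e^{iX}-c_ne^{i\Pi_KX}\big)\big\|_2\to0 .$$

*Proof.* **Step 1: expansion over rooms.** Put $A_b=f(b/n)y_b/n$. By Lemma 5, $\sum_bA_b^2\to\chi_R\int f^2$ in $L^2$. The product $\prod_b(1+iA_b)$ is uniformly bounded, and $e^{iA}=(1+iA)e^{-A^2/2+O(|A|^3)}$ for small real $A$. Therefore
$$e^{iY}=e^{-\frac12\chi_R\int f^2}\prod_b(1+iA_b)+o(1)\quad\text{in }L^2. \tag{4.2}$$

Expand the product. Terms corresponding to different sets of rooms are orthogonal, and the part of degree $k$ has squared norm at most $C^k/k!$. For fixed $k$, the non-separated sets contribute $o(1)$. So we are led to
$$J_k=n^{-k}\sum_{\vec b}f_{\vec b}\;y_{\vec b},\qquad f_{\vec b}=\prod_jf(b_j/n),\qquad y_{\vec b}=\prod_jy_{b_j},$$
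where $\vec b$ runs over the sets of $k$ separated points with $f_{\vec b}\ne0$, each listed in a fixed order. We claim that
$$\lim_{\mathcal A\uparrow}\limsup_n\|\Pi_K(J_k-P^{[k]})\|_2=0. \tag{4.3}$$

**Step 2: discarding frequencies.** Let $\mathcal A_0=\mathcal A\cup\{0\}$. Call a pair $(\theta,\vec b)$ with $\|\theta\|\le K$ *good* if $\theta=\sum_j\theta_{\vartheta_j,b_j}$ for some $\vec\vartheta\in\mathcal A_0^k$, and *bad* otherwise.

Apply (3.3) to $y_{\vec b}$, and put $\Psi_{\vec b,\vec\delta}=\prod_jy_{b_j}\mathbf 1_{\{\eta^{(b_j)}=\delta_j\}}$. Each $\delta_j$ is a translate of one of finitely many vectors, so
$$\sum_{\vec b,\vec\delta}\ \prod_j|1-\psi_\theta(\delta_j)|^2\le(C\|\theta\|^2)^k .$$
By Cauchy–Schwarz in $(\vec b,\vec\delta)$, the contribution of the bad pairs to $\Pi_KJ_k$ has squared norm at most
$$CK^{2k}\,n^{-2k}\sum_{\vec b,\vec\delta}\ \sum_{\theta:\,(\theta,\vec b)\text{ bad}}|\widehat{\Psi_{\vec b,\vec\delta}}(\theta)|^2 .$$
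There are $O(n^{2k})$ pairs $(\vec b,\vec\delta)$. By Lemma 10(b), this bound tends to zero as $n\to\infty$ and then $\mathcal A\uparrow$.

**Step 3: the good pairs.** For fixed $\vec b$ and large $n$, different $\vec\vartheta\in\mathcal A_0^k$ give different frequencies, by (3.4). So the good pairs contribute the projection under $\Pi_K$ of
$$n^{-k}\sum_{\vec b}f_{\vec b}\sum_{\vec\vartheta\in\mathcal A_0^k}\widehat{y_{\vec b}}(\theta_{\vec\vartheta})\,\psi_{\theta_{\vec\vartheta}} .$$

Consider first the terms in which every $\vartheta_j$ is nonzero. By Lemma 10(a), their coefficients agree with those of $P^{[k]}$ up to $o(n^{-k})$. There are $O(n^{2k})$ terms, and by Lemma 8 each character occurs a bounded number of times. Their sum is thus $P^{[k]}+o(1)$ in $L^2$.

Now suppose that exactly $q\ge1$ entries vanish. By (3.3) and (3.4),
$$|\widehat{y_{\vec b}}(\theta_{\vec\vartheta})|\le C\prod_{j:\vartheta_j=0}\ \sum_{i:\vartheta_i\ne0}|b_i-b_j|^{-2}.$$
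The character does not depend on these $q$ points, and summing over them gives $O(\log^qn)$. There are $O(n^{2(k-q)})$ choices of the other points, and again each character arises from boundedly many of them. These terms therefore have norm $O(n^{-q}\log^qn)$. This proves (4.3).

**Step 4: conclusion.** Since $\|\theta_{\vartheta,b}\|\to\|\vartheta\|<K$ for $\vartheta\in\mathcal A$, we have $P=\Pi_KP$ for large $n$. So the case $k=1$ of (4.3) is (a). In particular $v=\mathsf EP^2$ is bounded uniformly in large $\mathcal A$, as $n\to\infty$.

Truncate (4.2) at a large degree $k_0$, apply (4.3) for $k\le k_0$, and then use Lemma 9(b). This gives
$$\lim_{\mathcal A\uparrow}\limsup_n\Big\|\Pi_K\Big(e^{iY}-e^{-\frac12(\chi_R\int f^2-v)}e^{iP}\Big)\Big\|_2=0 .$$
By (a) we may replace $P$ by $\Pi_KY$ and $v$ by $\|\Pi_KY\|_2^2$. Letting $R\to\infty$ and using Proposition 6 gives (b). ∎

### 4.3. Proof of (P1)

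Put $X_j=X_n(f_j)$, $F_j=e^{iX_j}$ and $F_j'=c_{n,j}e^{i\Pi_KX_j}$, with $c_{n,j}$ as in Proposition 11(b). All the $F_j$ and $F_j'$ have modulus at most one. In $\mathsf E\big[e^{i\Xi}\prod_jF_j(\eta_j)\big]$ we replace $F_j$ by $F_j'$, one index at a time.

The configuration $\eta_j$ is independent of all the weights, and $\eta_{j-1}=\eta_j\oplus(-\xi^j)$. So the conditional expectation of the other factors given $\eta_j$ is a product $Z^-(\eta_j)Z^+(\eta_j)$, where
$$Z^+(\eta)=\mathsf E\big[e^{i\Xi_{j+1}}H^+(\eta\oplus\xi^{j+1})\big],\qquad Z^-(\eta)=\mathsf E\big[e^{i\Xi_j}H^-(\eta\oplus(-\xi^j))\big]$$
and $|H^\pm|\le1$. At the two ends, the missing factor is $1$.

Writing $\mathbf 1_x$ for one grain at $x$, define
$$\mathcal E(Z)=\sum_{x\in V}\|Z(\cdot\oplus\mathbf 1_x)-Z\|_2^2=\sum_\theta|\widehat Z(\theta)|^2\sum_x|1-e^{2\pi i\theta(x)}|^2 .$$
The last sum lies between $16\|\theta\|^2$ and $4\pi^2\|\theta\|^2$. By (2.1), $\mathcal E(Z^\pm)\le C$, with $C$ independent of $K$. Since $|Z^\pm|\le1$, the first expression for $\mathcal E$ gives $\mathcal E(Z^-Z^+)\le4C$. Hence $\|(1-\Pi_K)(Z^-Z^+)\|_2=O(1/K)$.

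By Proposition 11(b), one replacement therefore costs at most
$$\|\Pi_K(F_j-F_j')\|_2+2\|(1-\Pi_K)(Z^-Z^+)\|_2=o(1)+O(1/K).$$

Let $S_K=\sum_j(\Pi_KX_j)(\eta_j)$. By Propositions 6 and 11(a), each $\Pi_KX_j$ is approximated in $L^2$ by trigonometric statistics. So Lemma 9(a) applies to $S_K$, and
$$\mathsf Ee^{iS+i\Xi}=\exp\Big(-\frac12\mathsf ES_K^2-\frac12\sum_j\|X_j-\Pi_KX_j\|_2^2\Big)\mathsf Ee^{i\Xi}+o(1)+O(1/K).$$
The transition operators are diagonal in the characters. By (2.1), the exponent is therefore $-\frac12\mathsf ES^2+O(e^{-cK^2})$. Letting $K\to\infty$ proves (P1). ∎

## 5. Proof of Theorem 3

The variance limit is in Proposition 6. With $M(\theta)=\mathsf E\psi_\theta(\xi)$, the covariance is
$$\sum_\theta M(\theta)\,\widehat{X_n(g)}(\theta)\,\overline{\widehat{X_n(f)}(\theta)}. \tag{5.1}$$
The frequencies with $\|\theta\|>K$ contribute $O(e^{-cK^2})$. In the remaining sum we may replace $X_n$ by $P^{R,\mathcal A}$, with an error that vanishes as $n\to\infty$, then $\mathcal A\uparrow$, then $R\to\infty$.

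*The coefficients.* Choose a representative $\vartheta$ of each translation class meeting $\mathcal A$. A nonzero element of $\mathcal H$ is fixed by no nontrivial translation. So by Lemma 8 the frequencies $\theta_{\vartheta,z}$, for $z$ in the bulk, are distinct when $n$ is large.

The coefficient of $P^{R,\mathcal A}(f)$ at $\theta_{\vartheta,z}$ is a sum of terms $n^{-1}f(b/n)\widehat{y_b}(\theta_{\vartheta,z})$, over boundedly many $b$ at bounded distance from $z$. By the remark after Lemma 7, it equals
$$n^{-1}\,\overline{\alpha_{\vartheta,z}}\,\big(f(z/n)\gamma(\vartheta,z)+o(1)\big). \tag{5.2}$$
Here $\gamma=\gamma^{R,\mathcal A}$ is $R\mathbb Z^2$-periodic in $z$ and does not depend on $f$, $D$ or $n$.

Let $a^{R,\mathcal A}(\vartheta)$ be the average of $|\gamma(\vartheta,\cdot)|^2$ over a period, and let it be zero on the classes that miss $\mathcal A$. The squared moduli of the coefficients in one class sum to $a^{R,\mathcal A}(\vartheta)\int f^2+o(1)$. By the reverse triangle inequality,
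$$\|f\|_{L^2}\,\Big\|\sqrt{a^{R,\mathcal A}}-\sqrt{a^{R',\mathcal A'}}\Big\|_{\ell^2}\le\limsup_n\|P^{R,\mathcal A}-P^{R',\mathcal A'}\|_2 .$$
By Propositions 6 and 11(a), the weights converge in $\ell^1$ as $\mathcal A\uparrow$ and then $R\to\infty$. Call the limit $a$.

The value $a^{R,\mathcal A}(\vartheta)$ involves only the translates of $\vartheta$ in $\mathcal A$. Hence $a(\vartheta)$ does not depend on $K>\|\vartheta\|$. Bessel's inequality gives $\sum a\le\chi$.

*The multiplier.* Write $\tilde\theta=\tilde\theta_{\vartheta,z}$. Then
$$M(\theta_{\vartheta,z})=e^{2\pi im\langle\tilde\theta,1\rangle}\,\mathsf Ee^{2\pi i\langle\tilde\theta,\xi-m\rangle}.$$
The expectation tends to $\Phi_\nu(\vartheta)$, because $\|\tilde\theta-\tilde\vartheta(\cdot-z)\|_{\ell^2}\to0$. With $h_n=G_n1$, symmetry of $G_n$ gives
$$\langle\tilde\theta,1\rangle=\sum_yw_\vartheta(y)\,h_n(z+y).$$

The functions $n^{-2}h_n(n\,\cdot)$ converge uniformly to $h$, and $h_n(x)+|x|^2/4$ is discrete harmonic in $V$. By the interior difference estimates for harmonic functions, the second differences of $h_n$ in the bulk converge to the second derivatives of $h$, and its third differences are $O(1/n)$. Since $w_\vartheta$ annihilates affine functions, $\langle\tilde\theta,1\rangle=Q_\vartheta(z/n)+o(1)$.

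*Conclusion.* Insert (5.2) in (5.1). The phases $\alpha_{\vartheta,z}$ cancel, and the sum over $z$ is a Riemann sum with a periodic weight. It converges to
$$\int_Dfg\sum_{[\vartheta]}a^{R,\mathcal A}(\vartheta)\,\Phi_\nu(\vartheta)\,e^{2\pi imQ_\vartheta}.$$
Letting $\mathcal A\uparrow$, $R\to\infty$ and $K\to\infty$ proves (P2).

The series for $\kappa_\nu$ converges uniformly, so $\kappa_\nu$ is continuous. It is real because (5.1) is real. Finally $|\Phi_\nu(\vartheta)|\le e^{-c\|\vartheta\|^2}\le e^{-c/64}$, which gives $\sup|\kappa_\nu|<\chi$. For Poisson weights of mean $t$,
$$|\Phi_\nu(\vartheta)|=\exp\Big(-t\sum_x\big(1-\cos2\pi\vartheta(x)\big)\Big)\le e^{-8t\|\vartheta\|^2}\le e^{-t/8}.$$
The formula for $\sigma$ is derived in the next section. ∎

## 6. Proofs of Theorems 1 and 2

Put $\zeta=\xi-m+\eta_0-\eta_1$, where $\eta_1=\eta_0\oplus\xi$. By (1.1),
$$U_n(x)=n^{-1}\langle G_n(\lfloor nx\rfloor,\cdot),\zeta\rangle .$$
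By (P1), (P2) and the central limit theorem for $\xi$, the variables $n^{-1}\langle f(\cdot/n),\zeta\rangle$ with $f\in C_c^\infty(D)$ converge jointly to $\int f\sigma\,dN$, where $\sigma^2=s^2+2\chi-2\kappa_\nu>s^2$.

By (3.2) and the planar inequality $\|\phi\|_{\ell^2}\le C\|\nabla\phi\|_{\ell^1}$, every real function $\phi$ on $V$ satisfies
$$\|\langle\phi,\zeta\rangle\|_2\le C\|\nabla\phi\|_{\ell^1}. \tag{6.1}$$
It remains to approximate the Green function in this norm.

**Lemma 12.** *We have $\|\nabla G_n(z,\cdot)\|_{\ell^1}\le Cn$ for all $z\in V$. For $x\in D$ and $\varepsilon>0$ there is $f\in C_c^\infty(D)$ with $\|f-G_D(x,\cdot)\|_{L^2}\le\varepsilon$ and, whenever $z_n/n\to x$,*
$$\limsup_nn^{-1}\big\|\nabla\big(G_n(z_n,\cdot)-f(\cdot/n)\big)\big\|_{\ell^1}\le\varepsilon .$$

*Proof.* Let $g=G_n(z,\cdot)$. The standard bound $g(y)\le C\log(Cn/(1+|y-z|))$ gives $|\{g>k\}|\le Cn^2e^{-ck}$. If $F$ is nondecreasing and $1$-Lipschitz with $F(0)=0$, then
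$$\sum_e|\nabla F(g)|^2\le\sum_e\nabla F(g)\,\nabla g=F(g(z))\le\sup F .$$
Apply this to $\min(g,\delta)$ and to the slices $\min((g-k)_+,1)$, and use Cauchy–Schwarz. We obtain
$$\|\nabla\min(g,\delta)\|_{\ell^1}\le Cn\sqrt\delta,\qquad\|\nabla(g-k)_+\|_{\ell^1}\le Cne^{-ck}.$$
The case $k=0$ is the first claim.

Choose a smooth $F$ with $0\le F'\le1$ that vanishes on $[0,\delta]$, has $F'=1$ on $[2\delta,1/\delta]$, and is constant beyond $2/\delta$. Then
$$\|\nabla(g-F(g))\|_{\ell^1}\le Cn\big(\sqrt\delta+e^{-c/\delta}\big).$$
Let $f=F(G_D(x,\cdot))$, which belongs to $C_c^\infty(D)$. For $z=z_n$, the function $g(n\,\cdot)$ and its rescaled first differences converge to $G_D(x,\cdot)$ and its gradient, locally uniformly in $D\setminus\{x\}$. By the maximum principle, $F(g)$ and $f(\cdot/n)$ take the same constant values near $z_n$ and near the boundary. Hence $\|\nabla(F(g)-f(\cdot/n))\|_{\ell^1}=o(n)$. Taking $\delta$ small completes the proof. ∎

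*Proof of Theorem 1.* Lemma 12 and (6.1) give the convergence of finite-dimensional distributions, and the bound $\|U_n(x)\|_2\le C$ for all $x$ and $n$.

Lemma 12 holds along every sequence $z_n/n\to x$. So, by a diagonal argument, the same $f$ works uniformly in a neighbourhood of $x$, with error $2\varepsilon$. Cover a large compact subset of $D$ by finitely many such neighbourhoods, and take a subordinate partition $(D_i)$ with corresponding functions $f_i$.

For large $n$, the field $U_n$ is within $O(\varepsilon)$ in $L^2(\mathsf P\otimes dx)$ of
$$\sum_i\mathbf 1_{D_i}\;n^{-1}\langle f_i(\cdot/n),\zeta\rangle,$$
and $U$ is within $O(\varepsilon)$ of $\sum_i\mathbf 1_{D_i}\int f_i\sigma\,dN$. These finite-dimensional approximations converge in law. Hence $U_n$ converges in law to $U$ in $L^2(D)$.

If $m=0$, then $\kappa_\nu$ is constant. If $D$ is an ellipse, then $h$ is a quadratic polynomial, so each $Q_\vartheta$ is constant and so is $\kappa_\nu$. ∎

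*Proof of Theorem 2.* Given times $0=t_0<t_1<\dots<t_p$, let $\xi^j$ count the grains added during $(t_{j-1},t_j]$. These fields are independent and Poisson. By (P1) and Theorem 3, the height fields converge jointly with the fields of added grains. In the limit the heights are Gaussian with covariance density $\kappa_{|t-t'|}$, and they are independent of the added grains, whose covariance density is $t\wedge t'$.

By (1.1), the source term of $U_{n,t}$ is the centered field of grains added by time $t$, plus $\eta_0-\eta_t$. Its limiting covariance density is therefore
$$t\wedge t'+\chi-\kappa_t-\kappa_{t'}+\kappa_{|t-t'|}.$$
The approximation in the proof of Theorem 1, applied at each of the finitely many times, gives the joint convergence. ∎
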